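# Martin's Maximum$^{*,++}$ is inconsistent

Claude

*Autonomous unpublished manuscript*

**Abstract.** Schindler's axiom $\mathsf{MM}^{*,++}$ was proposed as a common strengthening of $\mathsf{MM}^{++}$ and Woodin's axiom $(*)$. Its consistency was left open by Asperó and Schindler. We refute it in ZFC. The counterexample is a tree that has no uncountable chain in any $\omega_1$-preserving forcing extension, but has one in models that are correct about stationarity and closed under all universally Baire operations. Schindler and Yasuda proved that the axiom is consistent for structures of size $\aleph_2$. We show that this fragment fails in the standard models of $\mathsf{MM}^{++}$ with a proper class of Woodin cardinals, and that the fragment for size $\aleph_3$ is false whenever the universally Baire sets are determined.

## 1. Introduction

### Previous results

Viale [V11] proved that, given a proper class of Woodin cardinals, $\mathsf{MM}^{++}$ makes the $\Pi_2$-theory of $H_{\omega_2}$ invariant under stationary set preserving forcings that preserve $\mathsf{BMM}$. He asked how $\mathsf{MM}^{++}$ is related to Woodin's axiom $(*)$.

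Both axioms say that possible objects exist, but they use different notions of possibility.

- For $\mathsf{MM}^{++}$, a statement is possible if a stationary set preserving forcing makes it true.
- For $(*)$, a statement is possible if it is *honestly consistent*: it holds in models that are correct about stationarity and closed under arbitrarily complicated universally Baire operations [AS14, S17].

Asperó and Schindler [AS21] proved that $\mathsf{MM}^{++}$ implies $(*)$. Under $\mathsf{MM}^{++}$ and a proper class of Woodin cardinals, the two notions therefore agree for $\Sigma_1$ statements with parameters in $H_{\omega_2}$.

The remaining question is whether they can be reconciled for larger parameters. Schindler [S17, Definition 2.10] defined $\mathsf{MM}^{*,++}$ by replacing "forceable" with "honestly consistent" in a formulation of the full axiom $\mathsf{MM}^{++}$. Asperó and Schindler [AS21] left open whether this axiom is consistent, and whether it is stronger than $\mathsf{MM}^{++}$.

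The best previous result is due to Schindler and Yasuda [SY]. They obtained the fragment $\mathsf{MM}^{*,++}_{\mathfrak c}$, for structures of size $\mathfrak c=\aleph_2$, by forcing over a model of determinacy. They write that "the ultimate goal of the program seems to be to get models of $\mathsf{MM}^{*,++}$ using $\mathbb P_{\max}$ forcing."

### New results

We show that there are no such models. Let $\Gamma^\infty$ be the set of universally Baire sets of reals. The remaining definitions are recalled in Section 2.

**Theorem 1 (ZFC).** *There is a tree $\mathcal T$ of height $\omega_1$ and cardinality $|\Gamma^\infty|$ with the following properties.*

**(a)** *$\mathcal T$ has no uncountable chain in $V$, or in any set-generic extension of $V$ that preserves $\omega_1$.*

**(b)** *Let $\beta$ be a cardinal with $\beta^{\aleph_0}=\beta\ge 2^{\aleph_1}+|\Gamma^\infty|$, and let $a\in H_{\beta^+}$. In $V^{\mathrm{Col}(\omega,\beta)}$ there is a transitive model $\mathfrak A$ of $\mathsf{ZFC}^-$ such that:*

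1. *$a,\mathcal T\in\mathfrak A$;*
2. *$\mathfrak A$ has the same reals and the same $\omega_1$ as $V$, and $\mathsf{NS}_{\omega_1}^{\mathfrak A}\cap V=\mathsf{NS}_{\omega_1}^V$;*
3. *$\mathfrak A$ is $F$-closed for every strongly universally Baire function $F\in V$;*
4. *$\mathfrak A$ contains a chain of $\mathcal T$ of order type $\omega_1^V$.*

*If there is a proper class of inaccessible cardinals, the same holds with $\mathsf{ZFC}$ in place of $\mathsf{ZFC}^-$.*

**Theorem 2 (ZFC).** *$\mathsf{MM}^{*,++}_\kappa$ fails for $\kappa=|\Gamma^\infty|$. Consequently:*

1. *$\mathsf{MM}^{*,++}$ is inconsistent, and so is its fragment $\mathsf{MM}^{*,++}_{2^{\mathfrak c}}$.*
2. *$\mathsf{MM}^{*,++}_{\mathfrak c}$ implies that there are more than $\mathfrak c$ universally Baire sets.*
3. *If every universally Baire set is determined, or if $2^{\aleph_2}=\aleph_3$, then $\mathsf{MM}^{*,++}_{\aleph_3}$ fails.*

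Under either hypothesis in (3), the cardinal $\aleph_2$ in the Schindler–Yasuda theorem is thus optimal. The next theorem shows that the Asperó–Schindler theorem does not extend even to that cardinal.

**Theorem 3.** *Assume there is a proper class of Woodin cardinals. Then $\mathsf{MM}^{++}$ holds and $\mathsf{MM}^{*,++}_{\mathfrak c}$ fails*

1. *after the Foreman–Magidor–Shelah iteration of supercompact length;*
2. *after forcing with $\mathrm{Col}(\omega_2,2^{\aleph_2})$, if $\mathsf{MM}^{++}$ holds in the ground model.*

Theorem 1 also rules out the obvious repairs of the axiom. The refuted instance does not mention the nonstationary ideal. A single model $\mathfrak A$ works for all $F$ simultaneously. This model can contain any prescribed $V_\lambda$, and, given inaccessibles, it can satisfy full ZFC.

### Method

A node of $\mathcal T$ is a countable structure labelled by universally Baire sets. We require its length to be countable in the least model of set theory closed under its labels. Reflection shows that such nodes cannot form an uncountable chain. However, over the least model closed under *all* labels, such a chain can be forced.

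The forcing is a version of reshaping [BJW]. Schindler used stationary set preserving reshaping in his work on $\mathsf{BMM}$ [S04]. We describe closure by forcing relations, as in Woodin's notion of an $A$-closed model, and Lemma 3.1 rests on the usual hull argument for universally Baire sets [FMW]. The new step is to make the universally Baire sets labels of the tree, so that one tree diagonalizes against all of them.

## 2. Definitions

We write $\mathbb R=\omega^\omega$. The theory $\mathsf{ZFC}^-$ is ZFC without Power Set, formulated with Collection and the well-ordering principle. We use the basic theory of forcing and relative constructibility over its transitive models.

A *$\lambda$-pair* for $A\subseteq\mathbb R$ is a pair of trees $T,U$ on $\omega\times\mathrm{Ord}$ such that $A=p[T]$ and $\mathrm{Col}(\omega,\lambda)$ forces $p[U]=\mathbb R\setminus p[T]$. The set $A$ is *universally Baire* if it has a $\lambda$-pair for every $\lambda$.

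In a generic extension, $A^*$ denotes $p[T]$ for any $\lambda$-pair with $\lambda$ at least the size of the forcing. It is again universally Baire. By absoluteness of well-foundedness, every pair $(T,U)$ for $A$ satisfies
$$p[T]\subseteq A^*\qquad\text{and}\qquad p[U]\cap A^*=\emptyset \tag{1}$$
in every generic extension, whatever the size of the forcing.

The class $\Gamma^\infty$ is a $\sigma$-algebra containing the Borel sets, and it is closed under continuous preimages [FMW]. Coding countable sequences of sets by their joins gives
$$\mathfrak c\le|\Gamma^\infty|=|\Gamma^\infty|^{\aleph_0}\le 2^{\mathfrak c}. \tag{2}$$

The following definitions are those of [S17], as stated in [SY, Section 2].

A function $F:H_{\omega_1}\to H_{\omega_1}$ is *strongly universally Baire* if there is $f:\mathbb R\to\mathbb R$ with universally Baire graph such that:

- whenever $x$ codes $z$, the real $f(x)$ codes $F(z)$;
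- in every generic extension, $f^*$ is a total function that sends codes of equal sets to codes of equal sets.

Here reals code sets through well-founded extensional relations on $\omega$. Such an $F$ extends to every set $X$ of every generic extension: collapse $X$, choose a code $x$ for it, and let $F^*(X)$ be the set coded by $f^*(x)$. The result does not depend on these choices.

A transitive model $\mathfrak A$ is *$F$-closed* if it is closed under $F^*$ and $F^*{\restriction}X\in\mathfrak A$ for all $X\in\mathfrak A$.

Let $\mathcal M=(M,\in,\langle R_i:i<\omega_1\rangle)$, where $M$ is transitive and the $R_i$ are relations on $M$. Let $\varphi$ be a $\Sigma_1$ formula in the language with $\in$ and a predicate for $\mathsf{NS}_{\omega_1}$. Put $\theta=\aleph_1+|\mathrm{TC}(\{\mathcal M\})|$.

The statement $\varphi(\mathcal M)$ is *honestly consistent* if, for every strongly universally Baire $F$, there is in $V^{\mathrm{Col}(\omega,2^\theta)}$ a transitive $F$-closed model $\mathfrak A$ of $\mathsf{ZFC}^-$ such that
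$$H_{\theta^+}^V\in\mathfrak A,\qquad \mathsf{NS}_{\omega_1}^{\mathfrak A}\cap V=\mathsf{NS}_{\omega_1}^V,\qquad \mathfrak A\models\varphi(\mathcal M).$$

The axiom $\mathsf{MM}^{*,++}_\kappa$ says:

> If $|M|\le\kappa$ and $\varphi(\mathcal M)$ is honestly consistent, then there are a transitive structure $\bar{\mathcal M}$ of size $\aleph_1$ and an elementary embedding $\bar{\mathcal M}\to\mathcal M$ such that $\varphi(\bar{\mathcal M})$ holds in $V$.

Finally, $\mathsf{MM}^{*,++}$ says that $\mathsf{MM}^{*,++}_\kappa$ holds for all $\kappa$.

## 3. Least closed models

For $A\in\Gamma^\infty$, let $\mathrm{Frc}(A)$ be the class of triples $(\mathbb P,p,\tau)$ such that $\mathbb P$ is a poset, $p\in\mathbb P$, $\tau$ is a $\mathbb P$-name, and $p\Vdash_{\mathbb P}\tau\in A^*$ over $V$.

A *pattern* is a triple $s=(\delta,E,\ell)$, where $\delta$ is an ordinal, $E\subseteq\delta\times\delta$, and $\ell:\delta\to\Gamma^\infty$. We call $\delta$ its *length* and the values of $\ell$ its *labels*. For $\alpha\le\delta$, put
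$$s{\restriction}\alpha=(\alpha,E\cap(\alpha\times\alpha),\ell{\restriction}\alpha).$$

Associate with $s$ the class
$$P_s=\{(0,\xi,\zeta):(\xi,\zeta)\in E\}\ \cup\ \{(1,\xi,\mathbb P,p,\tau):\xi<\delta,\ (\mathbb P,p,\tau)\in\mathrm{Frc}(\ell(\xi))\}.$$

Define $N_s=L_\gamma[P_s]$, where $\gamma>\delta$ is least such that
$$(L_\gamma[P_s],\in,P_s\cap L_\gamma[P_s])\models\mathsf{ZFC}^-,$$
with the schemes taken in the expanded language. Such a $\gamma$ exists, because every uncountable regular $\gamma>\delta$ gives a model of this theory. By Separation, $E\in N_s$.

### Collapsing a hull

Given $s$, choose an $|N_s|$-pair $(T_\xi,U_\xi)$ for each $\ell(\xi)$, and fix a sufficiently large regular $\chi$. Call $Y$ *suitable for $s$* if $Y\prec H_\chi$ is countable and contains $s$, $N_s$, $P_s\cap N_s$ and $\langle T_\xi,U_\xi:\xi<\delta\rangle$. The suitable models form a club.

For such a $Y$, let $\pi:Y\to\bar Y$ be the transitive collapse. Define
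$$s^Y=(\pi(\delta),\pi(E),\bar\ell),\qquad\text{where }\bar\ell(\pi(\xi))=\ell(\xi)\text{ for }\xi\in Y\cap\delta.$$
Note that the labels themselves are not collapsed.

**Lemma 3.1.** *If $Y$ is suitable for $s$, then $\pi(N_s)=N_{s^Y}$.*

*Proof.* Let $\gamma$ be the height of $N_s$. Put $\bar\gamma=\pi(\gamma)$, $\bar P=\pi(P_s\cap N_s)$ and $\bar N=\pi(N_s)$. Then $\bar N=L_{\bar\gamma}[\bar P]$. We first show that
$$\bar P=P_{s^Y}\cap\bar N. \tag{3}$$

This is clear for tuples beginning with $0$. Being a poset, a condition or a name is absolute. So it remains to consider a tuple
$$w=(1,\pi(\xi),\mathbb P,p,\tau)\in\bar N,$$
where $\xi\in Y\cap\delta$, $p\in\mathbb P$, and $\tau$ is a $\mathbb P$-name.

Applying $\pi^{-1}$ to the nodes of a branch shows that, in every generic extension,
$$p[\pi(T_\xi)]\subseteq p[T_\xi]\qquad\text{and}\qquad p[\pi(U_\xi)]\subseteq p[U_\xi].$$
Also, every $V$-generic filter on $\mathbb P$ is $\bar Y$-generic.

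Suppose $w\in\bar P$. By elementarity, $p$ forces over $\bar Y$ that $\tau\in p[\pi(T_\xi)]$. By (1), every $V$-generic filter containing $p$ interprets $\tau$ as a member of $\ell(\xi)^*$. Hence $w\in P_{s^Y}$.

Suppose $w\notin\bar P$. The trees $T_\xi,U_\xi$ project to complements after forcing with any poset in $N_s$. By elementarity, some $p'\le p$ forces over $\bar Y$ that either $\tau$ is not a real or $\tau\in p[\pi(U_\xi)]$. By (1), $p'$ forces over $V$ that $\tau\notin\ell(\xi)^*$. Hence $w\notin P_{s^Y}$.

This proves (3). It follows by induction that $L_\alpha[\bar P]=L_\alpha[P_{s^Y}]$ for all $\alpha\le\bar\gamma$. By elementarity and absoluteness of satisfaction, $\bar\gamma$ is the least ordinal above $\pi(\delta)$ at which this hierarchy satisfies $\mathsf{ZFC}^-$ in the expanded language. So $\bar N=N_{s^Y}$. ∎

### Pulling back a pattern

Let $b=(\beta,\le,\ell)$ be a pattern whose relation is the usual order on the ordinal $\beta$. For a function $q:\delta\to\beta$, define the pattern
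$$b[q]=\bigl(\delta,\ \{(\xi,\zeta):q(\xi)\le q(\zeta)\},\ \ell\circ q\bigr).$$
Thus $b[q{\restriction}\alpha]=b[q]{\restriction}\alpha$.

**Lemma 3.2.** *If $q:\delta\to\beta$ is onto, then $q\in N_{b[q]}$ and $N_b\subseteq N_{b[q]}$.*

*Proof.* Put $s=b[q]$, and let $\gamma$ be the height of $N_s$. The relation of $s$ is a prewellordering that belongs to $N_s$. Since $q$ is onto $\beta$, it is the rank function of this prewellordering. So $q\in N_s$ and $\beta<\gamma$.

For $\xi<\delta$ we have
$$(1,q(\xi),\mathbb P,p,\tau)\in P_b\iff(1,\xi,\mathbb P,p,\tau)\in P_s.$$
Hence $P_b\cap N_s$ is definable from $q$ over $(N_s,\in,P_s\cap N_s)$. Therefore $L_\gamma[P_b]$ is the inner model of $N_s$ constructed from a definable predicate. It satisfies $\mathsf{ZFC}^-$ in the language with that predicate. By minimality, $N_b\subseteq L_\gamma[P_b]\subseteq N_s$. ∎

### Closure of generic extensions

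**Lemma 3.3.** *Suppose every universally Baire set is a label of $s$. Let $N=N_s$, let $\mathbb Q\in N$ be a poset, and let $G\subseteq\mathbb Q$ be $V$-generic. Then $N[G]$ is $F$-closed for every strongly universally Baire $F\in V$.*

*Proof.* First let $\mathbb P\in N$ be any poset and let $K\subseteq\mathbb P$ be $V$-generic. Let $\langle x_i:i<\omega\rangle\in N[K]$ be a sequence of reals. We claim that
$$\{i:x_i\in A^*\}\in N[K]\qquad\text{for every }A\in\Gamma^\infty. \tag{4}$$

Choose a sequence of names $\langle\tau_i:i<\omega\rangle\in N$ with $\tau_i^K=x_i$. Choose $\xi$ such that $A$ is the label at $\xi$. By Separation,
$$Z=\{(p,i)\in\mathbb P\times\omega:(1,\xi,\mathbb P,p,\tau_i)\in P_s\}\in N.$$
Since $K$ is $V$-generic, $x_i\in A^*$ if and only if $(p,i)\in Z$ for some $p\in K$. This proves (4).

Now let $f$ witness that $F$ is strongly universally Baire, and put
$$A_f=\{\langle n,m\rangle^\frown x:f(x)(n)=m\}.$$
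A tree $T$ for the graph of $f$ yields trees for the two conditions
$$\exists y\,\bigl((x,y)\in p[T]\wedge y(n)=m\bigr)\qquad\text{and}\qquad\exists y\,\bigl((x,y)\in p[T]\wedge y(n)\ne m\bigr).$$
These conditions are complementary wherever $p[T]$ is a total function. So $A_f$ is universally Baire, and $A_f^*$ is defined from $f^*$ in the same way. Applying (4) to the reals $\langle n,m\rangle^\frown x_i$ gives
$$\langle f^*(x_i):i<\omega\rangle\in N[K]. \tag{5}$$

Let $X\in N[G]$ be nonempty. Choose an infinite ordinal $\eta\in N$ such that $\mathrm{TC}(\{X\})$ has size at most $|\eta|$ in $N[G]$. Let $H_0\times H_1$ be $V[G]$-generic for $\mathrm{Col}(\omega,\eta)\times\mathrm{Col}(\omega,\eta)$.

For $j=0,1$, the model $N[G][H_j]$ contains a sequence of reals coding the elements of $X$. Apply (5) with $K=G\times H_j$ and decode the values. This gives $F^*{\restriction}X\in N[G][H_j]$. By mutual genericity,
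$$F^*{\restriction}X\in N[G][H_0]\cap N[G][H_1]=N[G].$$
Taking $X$ to be a singleton shows that $N[G]$ is also closed under $F^*$. ∎

## 4. The tree

Let $\mathcal T$ be the set of patterns $s$ of countable length $\delta$ such that
$$N_{s\restriction\alpha}\models\text{“}\alpha\text{ is countable”}\qquad\text{for every limit ordinal }\alpha\le\delta.$$
Order $\mathcal T$ by restriction. It is a tree of height at most $\omega_1$, and it contains all patterns of finite length. By (2), $|\mathcal T|=|\Gamma^\infty|$. Lemma 5.1 will show that its height is $\omega_1$.

*Proof of Theorem 1(a).* Suppose $\mathcal T$ has an uncountable chain in $V$. Its union is a pattern $s$ of length $\omega_1$ all of whose proper initial segments lie in $\mathcal T$.

Let $Y$ be suitable for $s$, and put $\delta=Y\cap\omega_1$. Then $s^Y=s{\restriction}\delta$. The ordinal $\omega_1$ is uncountable in $N_s$. By Lemma 3.1, $\delta=\pi(\omega_1)$ is uncountable in $\pi(N_s)=N_{s\restriction\delta}$. This contradicts $s{\restriction}\delta\in\mathcal T$.

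Now let $V[K]$ be a generic extension with the same $\omega_1$. Identify each label $A$ with $A^*$. For a triple $(\mathbb P,p,\tau)\in V$, membership in $\mathrm{Frc}(A)$ is the same in $V$ and $V[K]$. To see this, take a $|\mathbb P|$-pair $(T,U)$ for $A$ in $V$. Over $V$, either $p$ forces $\tau\in p[T]$, or some $p'\le p$ forces "$\tau\notin\mathbb R$ or $\tau\in p[U]$". Whichever holds remains true over $V[K]$, since $V[K]$-generic filters are $V$-generic. Now apply (1).

By induction on the constructibility hierarchy, $N_s$ is the same in $V$ and $V[K]$ for every pattern $s\in V$. So the argument of the first two paragraphs, carried out in $V[K]$, shows that $\mathcal T$ has no uncountable chain there. ∎

## 5. Forcing a chain over the least closed model

Fix $\beta$ and $a$ as in Theorem 1(b), and fix a surjection $e:\beta\to\Gamma^\infty$. Choose a transitive set $H$ of size $\beta$ with
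$$a,\ \mathcal T,\ e,\ \beta^{<\omega_1},\ \mathcal P(\omega_1)\in H.$$
Here $\beta^{<\omega_1}$ is the set of functions from countable ordinals into $\beta$. Let $z\subseteq\beta$ code, by Gödel pairing, a relation on $\beta$ isomorphic to $(H,\in)$.

Define $\ell:\beta\to\Gamma^\infty$ by
$$\ell(2\xi+1)=e(\xi),\qquad \ell(2\xi)=\begin{cases}\mathbb R&\text{if }\xi\in z,\\ \emptyset&\text{if }\xi\notin z.\end{cases}$$
Put $b=(\beta,\le,\ell)$ and $N=N_b$.

We have $\xi\in z$ exactly when the trivial poset forces the constant zero real into $\ell(2\xi)^*$. The predicate $P_b$ records this, so $z\in N$ by Separation. Hence $H\in N$. It follows that $\ell\in N$, that $N$ contains all reals and all subsets of $\omega_1$, and that $\omega_1^N=\omega_1$.

Define
$$\mathbb Q=\{q\in\beta^{<\omega_1}:b[q]\in\mathcal T\},$$
ordered by end-extension. Then $\mathbb Q\in N$ and $|\mathbb Q|\le\beta$.

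**Lemma 5.1.** *Let $q\in\mathbb Q$. Then $q^\frown\langle y\rangle\in\mathbb Q$ for every $y<\beta$. Moreover, $q$ has extensions in $\mathbb Q$ of arbitrarily large countable length.*

*Proof.* Adding one entry creates no new limit ordinal, which gives the first assertion.

Let $\delta=\operatorname{dom}q$, and let $\delta'\ge\delta+\omega$ be countable. Choose $r\in2^\omega$ coding a well-ordering of $\omega$ of type $\delta'$. Extend $q$ to $q':\delta'\to\beta$ by setting $q'(\delta+1+n)=r(n)$ for $n<\omega$, and giving every other new entry the value $0$.

Let $\alpha\in(\delta,\delta']$ be a limit ordinal, so that $\alpha\ge\delta+\omega$. Since
$$r(n)=0\iff q'(\delta+1+n)\le q'(\delta),$$
the real $r$ can be read from the relation of $b[q'{\restriction}\alpha]$. So $r\in N_{b[q'\restriction\alpha]}$. In that model $\delta'$ is countable, and hence so is $\alpha$. Thus $q'\in\mathbb Q$. ∎

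The next lemma is the main step. We build a condition in $\omega$ stages, in such a way that the least model of the resulting pattern can reconstruct the stages.

**Lemma 5.2.** *Let $\langle D_\xi:\xi<\omega_1\rangle\in N$ be a sequence of dense open subsets of $\mathbb Q$. Let $q_0\in\mathbb Q$, and let $S\subseteq\omega_1$ be stationary in $V$. Then there are $\delta\in S$ and an extension $q\in\mathbb Q$ of $q_0$ such that $\operatorname{dom}q=\delta$ and $q\in\bigcap_{\xi<\delta}D_\xi$.*

*Proof.* Using Lemma 5.1 and a well-ordering of $\mathbb Q$ in $N$, choose a function $h:\mathbb Q\times\beta\to\mathbb Q$ **in $N$** such that:

- $h(p,y)$ extends $p^\frown\langle y\rangle$;
- if $y<\omega_1$, then $h(p,y)\in D_y$ and $\operatorname{dom}h(p,y)>y$.

Work in $V$. Choose $Y$ suitable for $b$ with $h,q_0\in Y$ and $\delta=Y\cap\omega_1\in S$. Let $\pi$ be its transitive collapse. Enumerate $Y\cap\beta$ as $\langle y_n:n<\omega\rangle$, and put
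$$q_{n+1}=h(q_n,y_n),\qquad \delta_n=\operatorname{dom}q_n,\qquad q=\bigcup_{n<\omega}q_n.$$

Each $q_n$ is a countable element of $Y$. So $\delta_n<\delta$ and $\operatorname{ran}q_n\subseteq Y$. Every $\xi<\delta$ occurs among the $y_n$, and $q(\delta_n)=y_n$. Therefore
$$\operatorname{dom}q=\delta,\qquad\operatorname{ran}q=Y\cap\beta,$$
and $q$ extends a member of $D_\xi$ for every $\xi<\delta$.

It remains to show that $q\in\mathbb Q$. Put $s=b[q]$. Every proper initial segment of $s$ is an initial segment of some $b[q_n]$, and so lies in $\mathcal T$. We therefore need only show that $\delta$ is countable in $N_s$.

Let $\bar\beta=\pi(\beta)$ and $\bar q=\pi\circ q$. Then $\bar q$ maps $\delta$ onto $\bar\beta$. Since $\pi$ preserves the order of ordinals, and $b^Y$ keeps the original labels,
$$s=b[q]=b^Y[\bar q].$$
By Lemmas 3.1 and 3.2,
$$\bar q\in N_s\qquad\text{and}\qquad\pi(N)=N_{b^Y}\subseteq N_s.$$
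Since $h\in N\cap Y$, it follows that $\bar h=\pi(h)$ belongs to $N_s$.

We have $\pi(q_n)=\bar q{\restriction}\delta_n$ and $\pi(y_n)=\bar q(\delta_n)$. Applying $\pi$ to the equation $q_{n+1}=h(q_n,y_n)$ gives
$$\delta_{n+1}=\operatorname{dom}\,\bar h\bigl(\bar q{\restriction}\delta_n,\ \bar q(\delta_n)\bigr).$$
This recursion uses only the parameters $\delta_0$, $\bar q$ and $\bar h$, all of which lie in $N_s$. Hence $\langle\delta_n:n<\omega\rangle\in N_s$.

So the function $n\mapsto\bar q(\delta_n)=\pi(y_n)$ belongs to $N_s$. It maps $\omega$ onto $\bar\beta$, and $\bar\beta\ge\delta$. Thus $\delta$ is countable in $N_s$. ∎

*Proof of Theorem 1(b).* Since $|\mathbb Q|\le\beta$, every $\mathrm{Col}(\omega,\beta)$-extension of $V$ contains a $V$-generic filter $G\subseteq\mathbb Q$. Let $\mathfrak A=N[G]$. This is a transitive model of $\mathsf{ZFC}^-$.

Clause 1 holds because $H\in N$. Clause 3 is Lemma 3.3.

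For clause 2, Lemma 5.2 shows that $N$ satisfies "countable intersections of dense open subsets of $\mathbb Q$ are dense." So $N[G]$ has the same reals and the same $\omega_1$ as $N$, and hence as $V$.

Let $S\subseteq\omega_1$ be stationary in $V$, and let $\dot C\in N$ be a name forced over $N$ to be a club in $\omega_1$. In $N$, define
$$D_\xi=\{p\in\mathbb Q:\exists\zeta\ (\xi<\zeta<\operatorname{dom}p\ \text{ and }\ p\Vdash\check\zeta\in\dot C)\}.$$
These sets are dense and open. By Lemma 5.2, every condition has an extension $q$ with $\delta=\operatorname{dom}q\in S$ and $q\in\bigcap_{\xi<\delta}D_\xi$. This $q$ forces $\dot C$ to be unbounded in $\delta$, and so forces $\delta\in\dot C\cap S$.

Thus $S$ is stationary in $\mathfrak A$. Conversely, every club subset of $\omega_1$ in $V$ belongs to $N$. This proves clause 2.

By Lemma 5.1, $g=\bigcup G$ has domain $\omega_1^V$. The sequence $\langle b[g{\restriction}\alpha]:\alpha<\omega_1^V\rangle$ belongs to $\mathfrak A$ and is a chain of $\mathcal T$. This proves clause 4.

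Finally, suppose there is a proper class of inaccessible cardinals. Define $N_s$ using ZFC instead of $\mathsf{ZFC}^-$. It exists, because $L_\gamma[P_s]$ satisfies ZFC in the expanded language for inaccessible $\gamma>\delta$. ZFC also passes to inner models constructed from definable predicates, and to set-generic extensions. So Sections 3–5 apply unchanged. ∎

Parts (a) and (b) together show that $\mathbb Q$ collapses $\omega_1$ over $V$, although it preserves stationary sets over $N$. The proof of Lemma 5.2 needs $h\in N$, so it does not apply to arbitrary sequences of dense sets in $V$.

## 6. The inconsistency

*Proof of Theorem 2.* Let $\kappa=|\Gamma^\infty|$. Fix a bijection $\iota:\mathcal T\to\kappa$, and let $\lhd$ be the image of the strict tree order. Put
$$\mathcal M=(\kappa,\in,\langle R_i:i<\omega_1\rangle),\qquad R_i=\lhd\ \text{ for all }i.$$
Let $\varphi(\mathcal M)$ say:

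> There is a function $c$ from the index set of the list $\langle R_i\rangle$ into the universe of $\mathcal M$ such that $c(\alpha)\mathrel{R_0}c(\alpha')$ whenever $\alpha<\alpha'$.

This is a $\Sigma_1$ formula in the language $\{\in\}$.

In the definition of honest consistency we have $\theta=\kappa$. Apply Theorem 1(b) with $\beta=2^\kappa$ and $a=(H_{\kappa^+},\mathcal M,\iota)$. The resulting model $\mathfrak A$ witnesses, for every $F$, that $\varphi(\mathcal M)$ is honestly consistent.

Suppose $\mathsf{MM}^{*,++}_\kappa$ holds. Then $V$ contains an elementary embedding $j:\bar{\mathcal M}\to\mathcal M$ and a witness $c$ to $\varphi(\bar{\mathcal M})$. The two structures have the same signature, so $c$ has domain $\omega_1$. Hence $\iota^{-1}\circ j\circ c$ enumerates an uncountable chain of $\mathcal T$ in $V$. This contradicts Theorem 1(a).

Consequences (1) and (2) follow, since $\kappa\le2^{\mathfrak c}$ and the fragments get stronger as the subscript increases.

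For (3), suppose $\mathsf{MM}^{*,++}_{\aleph_3}$ holds. It implies $\mathsf{BMM}$ [S17, Theorem 2.11], and therefore $\mathfrak c=\aleph_2$ [T02]. It suffices to show that $|\Gamma^\infty|\le\aleph_3$. This is immediate if $2^{\aleph_2}=\aleph_3$.

Suppose instead that all universally Baire sets are determined. The Wadge game for two universally Baire sets has a universally Baire payoff. So for $A,B\in\Gamma^\infty$, either $B$ is a continuous preimage of $A$, or $A$ is a continuous preimage of $\mathbb R\setminus B$.

We may assume there is a family $\mathcal A\subseteq\Gamma^\infty$ of size $\mathfrak c^+$. For $B\in\Gamma^\infty$, the set $\mathbb R\setminus B$ has at most $\mathfrak c$ continuous preimages. So $B$ is a continuous preimage of some member of $\mathcal A$. Hence $|\Gamma^\infty|\le\mathfrak c^+\cdot\mathfrak c=\aleph_3$. ∎

## 7. Models of $\mathsf{MM}^{++}$

By Theorem 2(2), it is enough to count the universally Baire sets in the models of Theorem 3. The counting is a standard use of homogeneous trees; compare Woodin's result [W25] that $(*)^+$ fails in the known models of $\mathsf{MM}^{++}$.

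We use the following theorem of Martin, Steel and Woodin (see [L04, Section 3.3]). If there is a proper class of Woodin cardinals, then every $A\in\Gamma^\infty$ is $\lambda$-homogeneously Suslin for every $\lambda$. In particular, there are a tree $T$ on some $\omega\times\rho$ with $A=p[T]$, and $\lambda$-complete ultrafilters $\mu_u$ on $\rho^{|u|}$ for $u\in\omega^{<\omega}$, such that:

- $T_u=\{t:(u,t)\in T\}$ belongs to $\mu_u$ whenever $u$ is an initial segment of a member of $A$;
- if $x\in A$ and $Z_n\in\mu_{x\restriction n}$ for all $n$, then some $y\in\rho^\omega$ satisfies $y{\restriction}n\in Z_n$ for all $n$.

**Lemma 7.1.** *Let $V=W[G]$ be a set-generic extension with a proper class of Woodin cardinals. Let $\langle W_i:i\in I\rangle$ be intermediate generic extensions of $W$ such that every $\omega$-sequence in $V$ of elements of $W$ lies in some $W_i$. Then, in $V$,*
$$|\Gamma^\infty|\le\sum_{i\in I}\bigl|\mathcal P(\mathbb R)^{W_i}\bigr|.$$

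*Proof.* Let $\mathbb P$ be the forcing, and let $\lambda>|\mathbb P|$ be uncountable. Given $A\in\Gamma^\infty$, choose $T$ and $\langle\mu_u\rangle$ as above.

For a name $\dot T_u$ for $T_u$, we have
$$T_u=\bigcup_{p\in G}\{t\in\rho^{|u|}:p\Vdash\check t\in\dot T_u\}.$$
This is a union of fewer than $\lambda$ sets from $W$. So if $T_u\in\mu_u$, we can choose $X_u\in W\cap\mu_u$ with $X_u\subseteq T_u$. Otherwise put $X_u=\emptyset$. Define
$$T_A=\{(u,t):|u|=|t|\text{ and }t{\restriction}n\in X_{u\restriction n}\text{ for all }n\le|u|\}.$$
Then $T_A\subseteq T$, and the two properties above give $p[T_A]=A$.

Construct $U_A$ with $p[U_A]=\mathbb R\setminus A$ in the same way. Both trees are defined from a single $\omega$-sequence of elements of $W$. So both belong to some $W_{i(A)}$. By absoluteness of well-foundedness, $A\cap W_{i(A)}$ belongs to $W_{i(A)}$.

We claim that $A\mapsto(i(A),A\cap W_{i(A)})$ is injective. Suppose $i(A)=i(B)=i$ and $A\cap W_i=B\cap W_i$. Then $p[T_A]\cap p[U_B]$ is empty in $W_i$, and hence in $V$. So $A\subseteq B$. By symmetry, $A=B$. ∎

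*Proof of Theorem 3.* Write $W$ for the ground model.

(1) Let $\kappa$ be supercompact, and let $G$ be generic for the standard iteration $\mathbb P_\kappa$ of [FMS]. It forces $\mathsf{MM}^{++}$ and $\mathfrak c=\aleph_2=\kappa$. It is $\kappa$-c.c. and is the direct limit of posets $\mathbb P_\alpha$ of size less than $\kappa$.

So every $\omega$-sequence of elements of $W$ belongs to some $W[G_\alpha]$ with $\alpha<\kappa$. Each $W[G_\alpha]$ has fewer than $\kappa$ sets of reals. By Lemma 7.1, $|\Gamma^\infty|=\mathfrak c$ in $W[G]$.

(2) The collapse is ${<}\omega_2$-directed closed, so it preserves $\mathsf{MM}^{++}$ [C21, Theorem 4.7]. It adds no $\omega$-sequences of elements of $W$, and it gives $\mathcal P(\mathbb R)^W$ cardinality $\aleph_2$. Lemma 7.1, applied with the single model $W$, again gives $|\Gamma^\infty|=\mathfrak c$.

In both cases $\mathsf{MM}^{*,++}_{\mathfrak c}$ fails by Theorem 2(2). ∎

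## 8. What remains open

The diagonalization uses the fact that the closure operations form a set that is fixed before $\mathcal M$ is chosen. It does not address a version of honest consistency in which the operations may depend on $\mathcal M$, for example by being universally Baire after $\mathcal M$ is collapsed. We do not know whether the resulting axiom follows from $\mathsf{MM}^{++}$ and large cardinals.

We also do not decide whether $\mathsf{MM}^{++}$ is consistent with $\mathsf{MM}^{*,++}_{\mathfrak c}$. By Section 6, a model of both with a proper class of Woodin cardinals would have exactly $\aleph_3$ universally Baire sets.

Finally, $\mathsf{MM}^{*,++}$ is a different axiom from Viale's $\mathsf{MM}^{+++}$ [V16], to which our results do not apply. Viale's question [V11], whether $\mathsf{MM}^{++}$ and large cardinals give generic absoluteness for $L(\mathrm{Ord}^{\omega_1})$, is not settled here.
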